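\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{{\it Proof:}\hspace{2ex}}
\newcommand{\epfv}{\hspace{1em}$\Box$\vspace{1em}}
\newcommand{\p}{\partial}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
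\newcommand{\cz}{\bC[z]}
\newcommand{\im}{\operatorname{Im}}

\title[The Factorial Conjecture and the Integral Conjecture]
{The Factorial Conjecture and the Integral Conjecture for Polytopes and Classical Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We first prove the factorial conjecture of van den Essen, Wright and Zhao in every dimension. We then deduce that a complex polynomial is zero if all its positive powers have integral zero over a polytope. We also obtain Zhao's integral conjecture and generalized image conjecture for the Laguerre, Jacobi and simplex weights in any number of variables, when the exponents are non-negative integers or generic. Finally, we show that both conjectures hold for every classical weight in one variable, and that both fail on balls from dimension two on.
\end{abstract}

\maketitle

\section{\bf Introduction}

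\subsection{Background and Motivation}

Let $z=(z_1,\dots,z_n)$ and $\bN=\{0,1,2,\dots\}$. Following Zhao \cite{Z}, a subspace $\cM\subset\cz$ is a {\it Mathieu subspace} if, whenever $f^m\in\cM$ for all $m\ge1$, every $g\in\cz$ satisfies $gf^m\in\cM$ for all large $m$.

Let $\sigma$ be a positive measure with finite moments on an open set $B\subset\bR^n$, and let $\cM_B(\sigma)$ be the space of polynomials with integral zero. If $d\sigma=w\,dz$ for the weight $w$ of a classical family of orthogonal polynomials, put $\Lambda_i=w^{-1}\circ\p_i\circ w$ and $\im'\Lambda=\cz\cap\sum_i\Lambda_i\cz$. Conjectures 3.2 and 3.1 of \cite{Z} are the following.

\begin{conj}\label{IntC} $(${\bf The Integral Conjecture}$)$
$\cM_B(\sigma)$ is a Mathieu subspace of $\cz$.
\end{conj}

\begin{conj}\label{GIC} $(${\bf The Generalized Image Conjecture}$)$
$\im'\Lambda$ is a Mathieu subspace of $\cz$.
\end{conj}

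By \cite[Lemma 2.5 and Proposition 3.3]{Z}, the space $\im'\Lambda$ is $\cz$ if it contains $1$, and is $\cM_B(\sigma)$ otherwise. So both conjectures follow from the property
\begin{align}\label{Star}
0\ne f\in\cz\ \Longrightarrow\ \int_B f^m w\,dz\ne0\ \text{ for infinitely many } m.
\end{align}
The basic case is $w=e^{-z_1-\cdots-z_n}$ on the positive orthant. Integration is then the linear functional $\cL$ given by
\[
\cL(z_1^{a_1}\cdots z_n^{a_n})=a_1!\cdots a_n!,
\]
and Eq.\,(\ref{Star}) amounts to a conjecture of van den Essen, Wright and Zhao \cite{EWZ}.

\begin{conj}\label{FC} $(${\bf The Factorial Conjecture}$)$
If $\cL(f^m)=0$ for all $m\ge1$, then $f=0$.
\end{conj}

The earlier work is as follows. In \cite{Z}, Conjecture \ref{IntC} is obtained for finitely supported measures and for the Lebesgue measure on an interval. The latter case rests on a theorem proved by Boyarchenko; see \cite{FPYZ}, which also treats further weights in one variable. Van den Essen and Zhao \cite{EZ} treated the one-variable Hermite weight and the one-variable Laguerre weights with rational exponent. Conjecture \ref{FC} was proved in \cite{EWZ} for $n=1$ and for some polynomials of special shape, and by Liu and Sun \cite{LS} for homogeneous polynomials in two variables. Eq.\,(\ref{Star}) for the cube with $w=1$ is the case without torus variables of the $xz$-conjecture of M\"uger and Tuset \cite{MT}.

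In 2026, Long disproved the Gaussian case \cite{DEZ} of Conjecture \ref{IntC} for $n\ge3$ \cite{L1}, the $xz$-conjecture with variables of both kinds \cite{L2}, and the Mathieu conjecture for all non-abelian compact connected Lie groups \cite{L3}. Wilson \cite{W} proved the Gaussian case for $n=2$, and named the factorial conjecture in several variables as one of the obstacles to extending his argument.

Our main theorem shows that the factorial conjecture is true, in a stronger form.

\begin{theo}\label{Main}
Let $n\ge1$, let $f_1,\dots,f_k\in\cz$ be nonzero, and let $g_1,\dots,g_k\in\cz$. If $\sum_j\cL(g_jf_j^m)=0$ for all $m\ge1$, then $\sum_j\cL(g_j)=0$.
\end{theo}

Taking $k=1$, $g_1=1$ and $f_1$ a power of $f$ gives the following.

\begin{corol}
Conjecture \ref{FC} holds for every $n$. Moreover, if $f\ne0$, then $\cL(f^m)\ne0$ for infinitely many $m$.
\end{corol}

The theorem also extends Boyarchenko's theorem to all dimensions.

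\begin{theo}\label{Poly}
Let $B\subset\bR^n$ be the interior of a finite union of $n$-dimensional convex polytopes, and let $w\in\cz$ satisfy $\int_Bw\,dz\ne0$. Then Eq.\,$(\ref{Star})$ holds.
\end{theo}

Recall the Laguerre weight $z^\alpha e^{-z}$ on $(0,\infty)$, the Jacobi weight $(1-z)^\alpha(1+z)^\beta$ on $(-1,1)$, and the weight $z_1^{\alpha_1}\cdots z_n^{\alpha_n}(1-\sum z_i)^{\alpha_{n+1}}$ on the standard simplex. All exponents are real and greater than $-1$.

\begin{theo}\label{Classical}
Eq.\,$(\ref{Star})$, and hence Conjectures \ref{IntC} and \ref{GIC}, hold in each of the following cases.

$(a)$ $w$ is a Cartesian product of Laguerre, Jacobi and simplex weights, and those of its exponents that are not in $\bN$ are algebraically independent over $\bQ$. This includes all choices of exponents in $\bN$, and almost all real choices.

$(b)$ $n=1$, and $w$ is the Hermite weight $e^{-z^2}$ or any Laguerre or Jacobi weight.
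\end{theo}

Polytopes cannot be replaced by convex bodies. Proposition \ref{Ball}, which adapts Long's examples, shows that both conjectures fail on balls for every $n\ge2$. The remaining exponents in $(a)$ are not settled here; see Remark \ref{Open}.

\subsection{Arrangement}
The idea of the proof is to replace integration over the orthant by a principal value integral over complex space. Vanishing of the moments forces the push-forward of this integral to have a point mass at $0$, while a principal value can have no such mass.

In Section \ref{S2}, we construct the principal values and exclude the point mass. The construction follows the theory of Herrera and Lieberman \cite{HL}.

In Section \ref{S3}, we show that if a family of integrals over a simplex vanishes, then so do the corresponding principal values. These are single-valued integrals in the sense of Brown and Dupont \cite{BD1}, and we use their Hodge-theoretic description of canonical forms \cite{BD2}. Lemma \ref{Span} is a variant of Andr\'e's normality theorem \cite{A2}.

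In Section \ref{S4}, we prove Theorem \ref{Main}. The passage to a number field and the reduction modulo primes follow Boyarchenko and \cite{EWZ}. The use of $G$-functions is modeled on arguments of Andr\'e \cite{A3} and Beukers \cite{Be}.

In Section \ref{S5}, we prove Theorems \ref{Poly} and \ref{Classical} and discuss balls.

\section{\bf Principal Value Integrals}\label{S2}

In Subsection \ref{S2.1} we prove a local convergence lemma. In Subsection \ref{S2.2} we use it to define two functionals $S$ and $T$ and to derive their properties.

\subsection{A Local Lemma}\label{S2.1}
A {\it profile} is a smooth function on $[0,\infty)$ that is constant near $0$ and constant near $\infty$. Fix a non-decreasing profile $\kappa$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$, and put $\tilde\kappa(x)=x\kappa'(x)$. Then $\tilde\kappa$ is a profile with $\tilde\kappa(\infty)=0$. We write $dV$ for Lebesgue measure.

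\begin{lemma}\label{Local}
Let $\phi$ be a smooth function with compact support in a polydisc with coordinates $u_1,\dots,u_N$. Let $k,b\in\bN^N$ and $l\in\{0,1\}^N$ satisfy $k_il_i=0$ whenever $b_i=0$. Put $r=u^{-b}$, $\cE=e^{\bar r-r}$ and
\[
K_\delta=\prod_{\nu=1}^s\kappa_\nu\big(p_\nu(u)\,|u^{c_\nu}|^2/\delta_\nu\big),
\]
where the $\kappa_\nu$ are profiles, the $p_\nu$ are smooth and positive, and $c_\nu\in\bZ^N$. Assume that each $K_\delta$ vanishes near $\{u_i=0\}$ whenever $b_i>0$ or $k_i>1$. Then, as $\delta_1,\dots,\delta_s\to0^+$ in any manner,
\[
\int K_\delta\,\phi\,\cE\,u^{-k}\bar u^{-l}\,dV\ \longrightarrow\ I\cdot\prod_\nu\kappa_\nu(\infty),
\]
where $I$ does not depend on the family $K_\delta$. The convergence is uniform if $\phi$ and the $p_\nu$ depend smoothly on a parameter in a compact set.
\end{lemma}

\pf For $\rho\in(0,\infty)^N$ put
\[
\Psi_\delta(u,\rho)=\phi(u)\prod_\nu\kappa_\nu\big(p_\nu(u)\rho^{2c_\nu}/\delta_\nu\big).
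\]
We recover $K_\delta\phi$ by setting $\rho_i=|u_i|$. Since all the functions $x^j\kappa_\nu^{(j)}(x)$ are bounded, we have:

(i) each iterated derivative of $\Psi_\delta$ by the operators $\p_{u_i}$, $\p_{\bar u_i}$, $\rho_i\p_{\rho_i}$ is bounded independently of $\delta$ and $\rho$;

(ii) for $\rho$ in a compact set, $\Psi_\delta=\phi\prod_\nu\kappa_\nu(\infty)$ once $\delta$ is small.

Suppose that $b_i>0$ for some $i$. Then $\cE=b_i^{-1}u^b\,u_i\p_{u_i}\cE$. Integrate by parts $M$ times in $u_i$. There are no boundary terms, because $K_\delta$ vanishes near $u_i=0$. The effect is to replace $k$ by $k-Mb$, and to apply to $\Psi_\delta$ a fixed polynomial in $u_i\p_{u_i}+\frac12\rho_i\p_{\rho_i}$. Properties (i) and (ii) persist, with a new $\phi$ that does not depend on $K_\delta$. So we may assume that $k_j\le0$ whenever $b_j>0$.

Now let $J=\{j: k_j>0\}$. For $j\in J$ we have $l_j=b_j=0$, so $\cE\,\bar u^{-l}$ does not involve $u_j$. Average the integrand over the arguments of the $u_j$ $(j\in J)$, which leaves $\rho$ fixed. In the Taylor expansion of $\Psi_\delta$ in $u_j,\bar u_j$, the terms of degree less than $k_j$ have average zero against $u_j^{-k_j}$, and the remainder is $O(|u_j|^{k_j})$. Apply this to each $j\in J$ in turn. By (i), the averaged integrand is bounded by a fixed multiple of the integrable function $\prod_j|u_j|^{-l_j}$. The lemma now follows from (ii) by dominated convergence, and all the bounds are uniform in a parameter.
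\epfv

\subsection{The Functionals $S$ and $T$}\label{S2.2}
Let $n\ge2$ and $d=n-1$. Put
\[
\bA=\{y\in\bC^n: y_1+\cdots+y_n=1\}\subset\bP^d,\qquad D=\{y_1\cdots y_n=0\}\subset\bA,
\]
and let $\Delta\subset\bA$ be the real simplex with vertices $e_1,\dots,e_n$. Write
\[
dy=dy_1\wedge\cdots\wedge dy_d,\qquad \Omega=\frac{dy}{y_1\cdots y_n}.
\]
The form $\Omega$ is the invariant form of the torus of $\bP^d$. Let $X=\bC\times\bA$, with coordinates $(r,y)$, and let $\bar X=\bP^1\times\bP^d$. We use the complex densities
\[
d\nu=\frac{dV(y)}{\bar y_1\cdots\bar y_n}\ \text{ on }\bA,\qquad
d\mu=\frac{e^{\bar r-r}}{\bar r}\,dV(r)\,d\nu\ \text{ on }X.
\]

A rational function $\zeta$ on $X$ is {\it admissible} if it is regular at the points $(0,e_i)$. A {\it gauge} is a function
\[
\varrho=|h|^2(1+|r|^2)^{-a}(1+|y|^2)^{-b},
\]
where $h$ is a nonzero polynomial on $X$ and $a,b\in\bN$. A {\it cutoff for $\zeta$} is a family $K_\delta=\prod_\nu\kappa_\nu(\varrho_\nu/\delta_\nu)$, formed from profiles and gauges, such that each $K_\delta$ vanishes near $\bar X\setminus X$ and near the poles of $\zeta$. For example, $\kappa(\varrho/\delta)$ is a cutoff if $h$ is a denominator of $\zeta$ and $a,b>\deg h$. We call it a {\it standard} cutoff. Omitting $r$, we use the same words on $\bA$, where admissible means regular at $e_1,\dots,e_n$.

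\begin{propo}\label{PV}
There is a linear functional $T$ on the admissible functions on $X$ such that, for every cutoff for $\zeta$,
\[
\lim_{\delta\to0}\int_XK_\delta\,\zeta\,d\mu=T(\zeta)\prod_\nu\kappa_\nu(\infty).
\]
If some $\kappa_\nu(\infty)$ is zero, the limit is still zero after the integrand is multiplied by a smooth function on $\bar X$. The same statements hold for $(\bA,d\nu)$, and we denote the resulting functional by $S$.
\end{propo}

\pf Put $\tilde\Omega=(dr/r)\wedge\Omega$. Up to a constant factor, $\zeta\,d\mu$ is $e^{\bar r-r}\zeta\,dr\wedge dy\wedge\overline{\tilde\Omega}$. By Hironaka's theorem, choose a smooth projective $Y$ and a birational morphism $Y\to\bar X$ such that the exceptional locus and the preimages of the toric boundary, of $\bar X\setminus X$, and of the zeros of all polynomials involved form a simple normal crossing divisor.

We claim that if $\tilde\Omega$ has a pole along a prime divisor $P\subset Y$, then the pole is simple, and either $r=\infty$ on $P$ or $\zeta\,dr\wedge dy$ is regular along $P$. Let $C\subset\bar X$ be the image of $P$. At a general point of $C$, choose coordinates $v_1,\dots,v_n$ in which the toric boundary is $v_1\cdots v_s=0$. Then $\tilde\Omega$ is a unit times
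\[
v_{s+1}\cdots v_n\;d\log v_1\wedge\cdots\wedge d\log v_n,
\]
so its pole along $P$ is simple. If $C$ were smaller than the stratum $v_1=\dots=v_s=0$, we could take $v_n$ to vanish on $C$, and there would be no pole. Hence $C$ is a closed toric stratum. Unless it lies in $r=\infty$, it contains a point $(0,e_i)$, where $\zeta\,dr\wedge dy$ is regular. This proves the claim.

Now take a partition of unity on $Y$, subordinate to small charts adapted to the divisor. Each gauge is locally a positive smooth function times $|u^c|^2$. Near a point where $r=\infty$, we absorb a unit into a coordinate to get $r=u^{-b}$. Near any other point, $e^{\bar r-r}$ is smooth and we take $b=0$. By the claim, Lemma \ref{Local} applies in every chart. Any two cutoffs can be treated on the same $Y$, so $T(\zeta)$ is well defined. Linearity follows by using a common cutoff. The proof for $\bA$ is the same, with $b=0$ throughout.
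\epfv

\begin{propo}\label{Rules}
$(a)$ If $\eta/r$ is admissible, then $T(\p_r\eta-\eta)=0$.

$(b)$ If $\zeta$ is admissible and $S(\zeta(r,\cdot))=0$ for all but finitely many $r$, then $T(\zeta)=0$.

$(c)$ $T(1)=\pi S(1)$.
\end{propo}

\pf $(a)$ Let $\kappa(\varrho/\delta)$ be a standard cutoff for $\eta/r$, with $h(0,e_i)\ne0$ for all $i$. We have $(\p_r\eta-\eta)e^{\bar r-r}=\p_r(\eta e^{\bar r-r})$. Integrate by parts in $r$. Since $\eta/\bar r$ is bounded near $r=0$ on the support of the cutoff, no term arises there, and we get
\[
\int\kappa(\varrho/\delta)(\p_r\eta-\eta)\,d\mu
=-\int\tilde\kappa(\varrho/\delta)\Big(\frac{\eta\,\p_rh}{h}-a\,\frac\eta r\cdot\frac{|r|^2}{1+|r|^2}\Big)d\mu .
\]
The right side tends to zero by Proposition \ref{PV}, because $\tilde\kappa(\infty)=0$.

$(b)$ Take a standard cutoff, and $Y$ as above. Outside a finite set $\Sigma\ni0$ of values of $r$, the function $\zeta(r,\cdot)$ is admissible, and $r:Y\to\bP^1$ is a submersion on $Y$ and on every stratum of the divisor. There we may use $r$ as a coordinate and regard it as a parameter. By Lemma \ref{Local},
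\[
\int_\bA\kappa(\varrho/\delta)\,\zeta\,d\nu\ \longrightarrow\ S(\zeta(r,\cdot))
\]
uniformly on compact subsets of $\bC\setminus\Sigma$. Enlarge $\Sigma$ so that this limit is zero. Insert a further factor $\kappa(\varrho'/\delta')$, where $\varrho'$ is a gauge in $r$ alone that vanishes on $\Sigma$ and at infinity. For fixed $\delta'$, the integral over $X$ tends to zero as $\delta\to0$. The joint limit, which is $T(\zeta)$, is therefore zero.

$(c)$ Use the product of the cutoffs given by $(1+|r|^2)^{-1}$ and $(1+|y|^2)^{-1}$. The integral splits into two factors. In polar coordinates, the factor in $r$ tends to $2\pi\int_0^\infty J_1(2\rho)\,d\rho=\pi$, where $J_1$ is the Bessel function.
\epfv

The next proposition excludes a point mass.

\begin{propo}\label{NoAtom}
Let $f_j,g_j$ $(1\le j\le k)$ be polynomials on $X$, where each $f_j$ is nonzero and vanishes on $r=0$. If
\[
\sum_jT\Big(\frac{g_j}{t-f_j}\Big)=\frac ct
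\]
for all $t$ in a dense subset of $\bC^\times$, then $c=0$.
\end{propo}

\pf Put $\varrho_0=(1+|r|^2)^{-1}(1+|y|^2)^{-1}$. Then $d\mu_{j,\delta}=\kappa(\varrho_0/\delta)g_j\,d\mu$ is a finite complex measure with compact support in $X$. Put
\[
\Phi_{j,\delta}(t)=\int\frac{d\mu_{j,\delta}}{t-f_j}.
\]
Choose $Y$ as in the proof of Proposition \ref{PV}, for $g_j$ and $\varrho_0$, such that $f_j$ is a morphism $Y\to\bP^1$. For $t$ outside a finite set $\Sigma\ni0$, the fiber $f_j=t$ is smooth and transversal to all strata of the divisor. Along this fiber we take $u_1=f_j-t$ as a coordinate. Then $k_1=1$ and $l_1=b_1=0$, so Lemma \ref{Local} requires no cutoff in $u_1$, and $t$ enters as a smooth parameter. Hence $\Phi_{j,\delta}$ is continuous on $\bC\setminus\Sigma$, and converges there locally uniformly to $T(g_j/(t-f_j))$. Take one $\Sigma$ for all $j$. By continuity, $\sum_j\Phi_{j,\delta}\to c/t$ locally uniformly on $\bC\setminus\Sigma$.

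Let $\chi_\epsilon(t)=1-\kappa(|t|^2/\epsilon)$. For small $\epsilon$, the support of $\p_{\bar t}\chi_\epsilon$ misses $\Sigma$. The Cauchy--Pompeiu formula and Fubini's theorem give
\[
\sum_j\int\chi_\epsilon(f_j)\,d\mu_{j,\delta}
=-\frac1\pi\int\p_{\bar t}\chi_\epsilon(t)\sum_j\Phi_{j,\delta}(t)\,dV(t).
\]
For fixed small $\epsilon$, the right side tends to $c\,\chi_\epsilon(0)=c$ as $\delta\to0$. On the other hand, $|f_j|^2$ is a gauge, and the profile $1-\kappa$ vanishes at infinity. By Proposition \ref{PV}, the left side tends to zero as $(\delta,\epsilon)\to0$. Thus $c=0$.
\epfv

\section{\bf Periods of the Simplex}\label{S3}

The goal of this section is the following comparison between $S$ and integration over $\Delta$.

\begin{theo}\label{Transfer}
$(a)$ $S(1)\ne0$.

$(b)$ Let $Q$ be a polynomial on $X$ with $Q(0,y)=1$, and let $\zeta\in\bC(r)[y,1/Q]$. If $\int_\Delta\zeta(r,y)\,dy=0$ for all small $r\ne0$, then $S(\zeta(r,\cdot))=0$ for all but finitely many $r$.
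\end{theo}

In Subsection \ref{S3.1} we recall the Hodge theory that we need and prove two lemmas. The theorem is proved in Subsection \ref{S3.2}.

\subsection{Two Lemmas from Hodge Theory}\label{S3.1}
A {\it variation} means an admissible, graded-polarizable variation of rational mixed Hodge structure on a smooth connected complex algebraic curve. We use the following results; see \cite{PS} for a general account.

\begin{enumerate}
\item[(H1)] Variations form an abelian category with tensor products and duals. The unipotent part $\psi\cV$ of the limit mixed Hodge structure at a puncture is an exact functor of $\cV$. It commutes with tensoring by a constant variation \cite{SZ}, \cite{Sa}.
\item[(H2)] The local system underlying $\operatorname{Gr}^W\cV$ is semisimple \cite[4.2.6]{D}.
\item[(H3)] The global flat sections of $\cV$ form a constant subvariation. This is the theorem of the fixed part \cite{SZ}.
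\item[(H4)] Mixed Hodge modules are stable under pull-backs and direct images, and direct images with compact support commute with base change. A cohomology sheaf $\cF$ of a complex of mixed Hodge modules on $\bC$ restricts to a variation $\cV$ outside a finite set. The specialization map $\cF_0\to\psi\cV$ at $0$ is a morphism of mixed Hodge structures \cite{Sa}.
\item[(H5)] Let $Y$ be smooth and projective of dimension $d$. Let $D'+Z$ be a reduced simple normal crossing divisor, and put $U=Y\setminus Z$. Poincar\'e duality is an isomorphism of mixed Hodge structures
\[
H_d(U,U\cap D')\cong H^d(Y\setminus D',Z\setminus D')(d).
\]
Over $\bC$ the right side is computed by $\Omega_Y^\bullet(\log(D'+Z))(-Z)$. It has $F^1=0$ and $F^0=H^0(Y,\Omega^d_Y(D'))$ \cite{PS}, \cite{BD2}.
\end{enumerate}

\begin{lemma}\label{Span}
Let $\lambda$ be a rational flat section of a variation $\cV$ near a puncture, whose class in $\psi\cV$ is of type $(0,0)$. Then the smallest rational sub-local system $\cN\subset\cV$ containing $\lambda$ is a subvariation.
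\end{lemma}

\pf We use induction on the rank of $\cV$, and may assume $\cN\ne\cV$. Put $\cG=\operatorname{Gr}^W\cV$, and let $E$ be the space of homomorphisms of local systems $\cV\to\cG$. A simple quotient of $\cV/\cN$ is a composition factor of $\cG$, so it embeds in $\cG$ by (H2). Hence $E_0=\{e\in E: e(\lambda)=0\}$ is nonzero.

By (H3), $E$ has a mixed Hodge structure for which $E\otimes\cV\to\cG$ is a morphism of variations. Apply $\psi$. Since $\lambda$ is of type $(0,0)$, the map $E\to\psi\cG$, $e\mapsto e(\lambda)$, is a morphism of mixed Hodge structures. So its kernel $E_0$ is a mixed Hodge substructure. The kernel $\cV'$ of $\cV\to E_0^\vee\otimes\cG$ is then a proper subvariation containing $\lambda$. The class of $\lambda$ is still of type $(0,0)$ in $\psi\cV'\subset\psi\cV$, and the induction hypothesis applies to $\cV'$.
\epfv

\begin{lemma}\label{Fiber}
Let $h$ be a polynomial on $\bA$ with $h(e_i)\ne0$ for all $i$, and let $U=\{h\ne0\}$. Let $N$ be a rational mixed Hodge substructure of $H_d(U,U\cap D)$ with $F^0N_\bC\ne0$. Then there is a nonzero $\gamma\in N_\bC$ such that $S(\eta)=\int_\gamma\eta\,dy$ for every regular function $\eta$ on $U$.
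\end{lemma}

\pf Choose a resolution $Y\to\bP^d$ that is an isomorphism over $U$, such that $Z=Y\setminus U$ and the closure $D'$ of $U\cap D$ form a simple normal crossing divisor. An element of $H^0(Y,\Omega_Y^d(D'))$ gives a form on $\bP^d$ with at most simple poles along the $d+1$ coordinate hyperplanes. It is therefore a multiple of $\Omega$. By (H5) and the hypothesis, $\Omega\in H^0(Y,\Omega_Y^d(D'))$, and its class is a nonzero element of $N_\bC$. Since $N$ is rational, the conjugate class $\gamma$ also lies in $N_\bC$. It remains to show that $\int_\gamma\eta\,dy$ is a fixed nonzero multiple of $S(\eta)$.

Let $\cC^\bullet$ be the complex conjugate of the Dolbeault resolution of $\Omega_Y^\bullet(\log(D'+Z))(-Z)$. Its local sections are sums of products of a smooth form, some of the forms $d\bar u_i/\bar u_i$ for components of $D'+Z$, and the conjugate of a reduced equation of $Z$. It is a complex of fine sheaves with acyclic stalks along $Z$. Hence
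\[
\bar\Omega=\Theta+d\beta,
\]
where $\beta\in\Gamma(Y,\cC^{d-1})$ and $\Theta\in\Gamma(Y,\cC^d)$ is closed with compact support in $U$.

On $U$, the wedge product of a section of $\cC^\bullet$ with a holomorphic form restricting to zero on $D$ is locally integrable, and Stokes' formula for it has no boundary term along $D$. This product therefore realizes Poincar\'e duality. Thus $\int_\gamma\eta\,dy$ is a fixed nonzero multiple of $\int_U\eta\,dy\wedge\Theta$.

Let $\kappa(\varrho/\delta)$ be a standard cutoff formed from $h$. By Stokes' formula,
\[
\int\kappa(\varrho/\delta)\,\eta\,dy\wedge d\beta
=\pm\int\tilde\kappa(\varrho/\delta)\,\eta\,dy\wedge\bar\p\log\varrho\wedge\beta .
\]
The form $\bar\p\log\varrho\wedge\beta$ is again a section of $\cC^d$. Only its $(0,d)$-part contributes, and this part has only simple antiholomorphic poles, along $D'$. The poles of $\eta\,dy$ lie in $Z$. So Lemma \ref{Local} applies, and the right side tends to zero. Therefore
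\[
\int_U\eta\,dy\wedge\Theta=\lim_{\delta\to0}\int\kappa(\varrho/\delta)\,\eta\,dy\wedge\bar\Omega,
\]
which is a fixed nonzero multiple of $S(\eta)$. Rescaling $\gamma$ finishes the proof.
\epfv

\subsection{Proof of Theorem \ref{Transfer}}\label{S3.2}
$(a)$ The group $H_d(\bA,D)$ is spanned by $[\Delta]$. By (H5) with $Y=\bP^d$, it has $F^1=0$ and $F^0=\bC\Omega$, so it is $\bQ(0)$. By Lemma \ref{Fiber} with $h=1$, the number $S(1)$ is a nonzero multiple of $\int_\Delta dy$.

$(b)$ Let $W=\{Q\ne0\}\subset X$, and let $q:W\to\bC$ be the projection to $r$. Its fibers $U_r$ are open in $\bA$, and $U_0=\bA$. Let $j:\bA\setminus D\to\bA$ be the inclusion, let $\mathcal K$ be the pull-back of $Rj_*\bQ$ to $W$, and put $\cF=R^dq_!\mathcal K(d)$. By base change and Poincar\'e duality,
\[
\cF_r=H_d(U_r,U_r\cap D)\quad\text{for every } r\in\bC.
\]
By (H4), $\cF$ restricts to a variation $\cV$ outside a finite set $\Sigma$. We take $\Sigma$ to contain $0$, the poles in $r$ of $\zeta$, and the zeros of the polynomials $Q(r,e_i)$.

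For small $r$ we have $\Delta\subset U_r$. The classes $[\Delta]$ form a section $\lambda$ of $\cF$ near $0$, which extends the generator of $\cF_0=\bQ(0)$. By (H4), $\lambda$ is of type $(0,0)$ in $\psi\cV$. By Lemma \ref{Span}, its monodromy translates span a subvariation $\cN$.

Let $r\notin\Sigma$. The inclusion $U_r\subset\bA$ induces a morphism of mixed Hodge structures $\cN_r\to H_d(\bA,D)=\bQ(0)$. This morphism is flat in $r$ and sends $\lambda$ to $[\Delta]$, so it is surjective. By strictness, $F^0(\cN_r)_\bC\ne0$.

The integral of $\zeta\,dy$ over a flat family of relative cycles is holomorphic in $r$. It vanishes for $\lambda$, and so by analytic continuation it vanishes for every translate of $\lambda$. Hence $\int_\gamma\zeta(r,y)\,dy=0$ for all $\gamma\in(\cN_r)_\bC$. Lemma \ref{Fiber} now gives $S(\zeta(r,\cdot))=0$.
\epfv

\section{\bf The Factorial Conjecture}\label{S4}

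In this section we prove Theorem \ref{Main}. Adding an unused variable if necessary, we assume $n\ge2$. We suppose that the theorem fails, so that
\begin{align}\label{Hyp}
V:=\sum_j\cL(g_j)\ne0,\qquad \sum_j\cL(g_jf_j^m)=0\quad(m\ge1).
\end{align}
Subsection \ref{S4.1} normalizes the data. Subsection \ref{S4.2} turns Eq.\,(\ref{Hyp}) into a relation between periods of the simplex, and Subsection \ref{S4.3} derives a contradiction.

\subsection{Reductions}\label{S4.1}

\begin{lemma}\label{Reduce}
We may assume that all $f_j,g_j$ have algebraic coefficients and that $f_j(0)=0$ for all $j$.
\end{lemma}

\pf Consider the $\bQ$-algebra generated by all the coefficients, by $V^{-1}$, and by the inverse of one nonzero coefficient of each $f_j$. By the Nullstellensatz it has a homomorphism to $\overline\bQ$. Applying this homomorphism preserves Eq.\,(\ref{Hyp}) and the conditions $f_j\ne0$. So we may assume that the coefficients lie in a number field.

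Let $c_1,\dots,c_s$ be the distinct nonzero values among the $f_j(0)$, and put
\[
A_i(m)=\sum_{j:\,f_j(0)=c_i}\cL(g_jf_j^m)\qquad(m\ge0).
\]
Let $\mathfrak p$ be a prime of residue characteristic $p$, at which all coefficients are integral and the $c_i$ are nonzero and distinct. We have $f_j^p\equiv f_j(0)^p$ modulo $(\mathfrak p,z_1^p,\dots,z_n^p)$, and $\cL$ maps this ideal into $\mathfrak p$. So Eq.\,(\ref{Hyp}), with exponent $m+ep$, gives
\[
\sum_ic_i^{ep}A_i(m)\equiv0\pmod{\mathfrak p}\qquad(1\le e\le s).
\]
The Vandermonde determinant is a unit at $\mathfrak p$, so $A_i(m)\in\mathfrak p$. This holds for almost all $\mathfrak p$, and hence $A_i(m)=0$ for all $m\ge0$. We may therefore delete every $j$ with $f_j(0)\ne0$.
\epfv

\subsection{A Relation between Periods}\label{S4.2}
A {\it $G$-function} is a power series $\sum h_ir^i$ over a number field with three properties: it satisfies a nonzero linear differential equation over $\overline\bQ(r)$; all its Galois conjugates converge near $0$; and $h_0,\dots,h_i$ have a common denominator that grows at most exponentially in $i$. We use the following theorem; see \cite{A1}, \cite{DGS} or \cite[Part I]{A3}.

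\begin{theo}\label{CK} $(${\bf Chudnovsky--Chudnovsky and Katz}$)$
The linear differential equation of least order over $\overline\bQ(r)$ satisfied by a $G$-function has only regular singularities on $\bP^1$.
\end{theo}

Substitute $z=ry$, so that $f_j$ and $g_j$ become polynomials on $X$. For any $\varphi\in\cz$ we have
\begin{align}\label{Polar}
\cL(\varphi)=\int_0^\infty e^{-r}r^d\int_\Delta\varphi(ry)\,dy\,dr .
\end{align}
Fix $t\in\overline\bQ^\times$ and put
\begin{align}\label{Xi}
Q=\prod_j(1-f_j/t),\qquad \xi=r^d\sum_j\frac{t\,g_j}{t-f_j}-d!\,V .
\end{align}
By Lemma \ref{Reduce}, $Q(0,y)=1$. Let $R$ be the ring obtained from $\bC[r,y,1/Q]$ by inverting the polynomials in $r$ that do not vanish at $0$. All elements of $R$ are admissible.

\begin{propo}\label{Lift}
There is an $\eta\in rR$ such that $\int_\Delta(\p_r\eta-\eta-\xi)\,dy=0$ for all small $r$.
\end{propo}

\pf Let $\cP$ be the space of germs at $r=0$ of the functions $\int_\Delta\zeta\,dy$ with $\zeta\in\bC(r)[y,1/Q]$. It is stable under $\p_r$. It is finite-dimensional over $\bC(r)$, since by Stokes' formula it is a quotient of the $d$-th algebraic de Rham cohomology of the pair $(\{Q\ne0\},D)$ over $\bC(r)$.

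Put $G=\int_\Delta\xi\,dy\in\cP$. Since $\int_\Delta dy=1/d!$, we have $G=\sum_{m\ge0}t^{-m}G_m$, where
\[
G_m(r)=r^d\sum_j\int_\Delta g_jf_j^m\,dy-\delta_{m,0}V .
\]
The polynomial $G_m$ is divisible by $r^m$, and has degree at most $C(m+1)$ for some integer constant $C$. By Eqs.\,(\ref{Hyp}) and (\ref{Polar}), $\int_0^\infty G_me^{-r}dr=0$ for all $m\ge0$.

Define the polynomial $H_m=-\sum_{i\ge0}G_m^{(i)}$. Then
\[
H_m'-H_m=G_m,\qquad H_m(0)=-\int_0^\infty G_me^{-r}dr=0 .
\]
Hence $H_m=e^r\int_0^re^{-s}G_m(s)\,ds$ is divisible by $r^{m+1}$. So $H=\sum_mt^{-m}H_m$ is a well-defined power series over a number field, and
\begin{align}\label{ODE}
H'-H=G,\qquad H(0)=0 .
\end{align}

We check that $H$ is a $G$-function. The series $G$ satisfies a linear differential equation over $\bC(r)$. As its coefficients are algebraic, it also satisfies one over $\overline\bQ(r)$, and then so does $H$. Each conjugate of $G$ is the same integral formed with conjugate data, so it converges near $0$. By Eq.\,(\ref{ODE}), each conjugate of $H$ converges as well.

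For the denominators, note that integrating a monomial of degree $e$ over $\Delta$ takes $d$ successive antiderivatives. The result has denominator dividing $\operatorname{lcm}(1,\dots,e+d)^d$. The coefficients of $H_m$ are integer combinations of those of $G_m$, and only the $H_m$ with $m<i$ contribute to the coefficients of $H$ up to order $i$. Let $M$ be a common denominator of $t^{-1}$ and the coefficients of all $f_j,g_j$. Then, after enlarging $C$,
\[
M^{2i+1}\operatorname{lcm}(1,\dots,C(i+1))^d
\]
is a common denominator up to order $i$. It grows exponentially by Chebyshev's estimate.

By Theorem \ref{CK}, the differential module over $\bC(r)$ generated by $H$ is regular at infinity. Suppose that $H\notin\cP$. Then this module has the rank one quotient $(\cP+\bC(r)H)/\cP$, in which $H'=H$ by Eq.\,(\ref{ODE}). That quotient is irregular at infinity, which is impossible. Thus $H\in\cP$.

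Write $r^eH=\int_\Delta\eta_0\,dy$ with $e\ge0$ and $\eta_0\in R$. Since $H(0)=0$, the polynomial $\eta_0(0,y)$ has integral zero over $\Delta$. So $\eta_1=(\eta_0-\eta_0(0,y))/r$ lies in $R$ and satisfies $\int_\Delta\eta_1\,dy=r^{e-1}H$. After $e+1$ such steps, we get $H=\int_\Delta\eta\,dy$ with $\eta=r\eta_{e+1}$. The proposition now follows from Eq.\,(\ref{ODE}).
\epfv

\subsection{Proof of Theorem \ref{Main}}\label{S4.3}
Let $t\in\overline\bQ^\times$, and take $\eta$ from Proposition \ref{Lift}. By Theorem \ref{Transfer}, $(b)$ and Proposition \ref{Rules}, $(b)$, we have $T(\p_r\eta-\eta-\xi)=0$. By Proposition \ref{Rules}, $(a)$, it follows that $T(\xi)=0$. In view of Eq.\,(\ref{Xi}) and Proposition \ref{Rules}, $(c)$, this says that
\[
\sum_jT\Big(\frac{r^dg_j}{t-f_j}\Big)=\frac{\pi\,d!\,S(1)\,V}{t}\qquad\text{for all } t\in\overline\bQ^\times .
\]
Proposition \ref{NoAtom} gives $S(1)V=0$. But $S(1)\ne0$ by Theorem \ref{Transfer}, $(a)$, and $V\ne0$ by Eq.\,(\ref{Hyp}). This contradiction proves the theorem.
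\epfv

\section{\bf Consequences for the Integral and Image Conjectures}\label{S5}

In Subsection \ref{S5.1} we deduce Theorems \ref{Poly} and \ref{Classical}, $(a)$. Subsections \ref{S5.2} and \ref{S5.3} deal with one variable and with balls, and do not use Theorem \ref{Main}.

Note that if Eq.\,(\ref{Star}) fails for $f$, then after replacing $f$ by a power we have $f\ne0$ and $\int_Bf^mw\,dz=0$ for all $m\ge1$. In each of the next three proofs we start from such an $f$.

\subsection{Polytopes and Products of Classical Weights}\label{S5.1}\mbox{}

{\it Proof of Theorem \ref{Poly}:}\hspace{2ex}Divide the closure of $B$ into simplices with disjoint interiors. On the $j$-th simplex, write $f$ and $w$ in its $n+1$ barycentric coordinates as homogeneous polynomials $f_j$ and $g_j$, of degrees $e$ and $e'$ independent of $j$. Absorb the Jacobian factor into $g_j$. Each $f_j$ is nonzero. By Eq.\,(\ref{Polar}) in $n+1$ variables,
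\[
\sum_j\cL(g_jf_j^m)=(em+e'+n)!\int_Bf^mw\,dz\qquad(m\ge0).
\]
The right side vanishes for $m\ge1$ but not for $m=0$. This contradicts Theorem \ref{Main}.
\epfv

{\it Proof of Theorem \ref{Classical}, $(a)$:}\hspace{2ex}Up to an affine change of variable, a Jacobi weight is a simplex weight. Let $\alpha=(\alpha_1,\dots,\alpha_s)$ list all the exponents of $w$. Homogenize $f$ separately in the barycentric coordinates of each simplex factor. This gives a nonzero $F\in\bC[x_1,\dots,x_s]$, with one variable for each exponent. Define
\[
\cL_\alpha(x^a)=\prod_i(\alpha_i+1)(\alpha_i+2)\cdots(\alpha_i+a_i).
\]
This is normalized integration against $x^\alpha e^{-\sum x_i}$ over the orthant. Polar coordinates in each group of barycentric variables show that $\cL_\alpha(F^m)$ is a nonzero multiple of $\int_Bf^mw\,dz$. So $\cL_\alpha(F^m)=0$ for all $m\ge1$.

Let $\mathcal Z$ be the set of $\beta\in\bC^s$ for which some nonzero $F_1$ with $\deg F_1\le\deg F$ satisfies $\cL_\beta(F_1^m)=0$ for all $m\ge1$. These equations are polynomial in $\beta$, homogeneous in $F_1$, and defined over $\bQ$. By elimination theory, $\mathcal Z$ is Zariski closed and defined over $\bQ$. For $\beta\in\bN^s$ we have $\cL_\beta(F_1^m)=\cL(x^\beta F_1^m)/\beta!$. So $\mathcal Z\cap\bN^s=\emptyset$ by Theorem \ref{Main}.

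However, $\alpha\in\mathcal Z$, and the coordinates of $\alpha$ outside $\bN$ are algebraically independent. Replacing those coordinates by $0$ therefore gives another point of $\mathcal Z$. That point lies in $\bN^s$, a contradiction.
\epfv

\subsection{The One-Variable Case}\label{S5.2}\mbox{}

{\it Proof of Theorem \ref{Classical}, $(b)$:}\hspace{2ex}Write $I(a)=\int_Baw\,dz$. Let $\varpi$ be $1$, $z$ or $1-z^2$ in the Hermite, Laguerre or Jacobi case, respectively. The operator $\Lambda=\p+w'/w$ maps $\varpi\cz$ into $\cz\cap\ker I$.

Clearly $f$ is not constant. The function $f/f'$ has a simple zero at each zero of $f$. So we can choose a polynomial $u$ with $u(0)=1$ such that $\chi=u(f)f/f'$ lies in $\varpi\cz$. Define $\theta:\cz\to\cz$ by $\theta a=\Lambda(\chi a)$. Then
\begin{align}\label{Theta}
I\circ\theta=0,\qquad \theta(f^ma)=f^m\big(\theta a+m\,u(f)\,a\big).
\end{align}

Let $N$ be the set of $a\in\cz$ such that $I(af^m)=0$ for all large $m$. It contains $1$, and it is stable under $\theta$ by Eq.\,(\ref{Theta}). It is a submodule of the finite $\bC[f]$-module $\cz$, so it is finitely generated, and $I(f^kN)=0$ for some $k$. By the Artin--Rees lemma, $N\cap f^e\cz\subset f^kN$ for some $e$.

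Let $c$ be a zero of $f$ of multiplicity $m_c$. Let $\alpha_c>-1$ be the exponent of $w$ at $c$, which is $0$ unless $c$ is an endpoint of $B$. For $j\ge0$ we have
\[
\theta(z-c)^j\equiv\frac{j+1+\alpha_c}{m_c}\,(z-c)^j\pmod{(z-c)^{j+1}}.
\]
These coefficients are nonzero, so $\theta$ is invertible on $\cz/(f^e)$. It is then invertible on the stable subspace $N/(N\cap f^e\cz)$. Hence $1\in\theta N+f^kN$, which gives $I(1)=0$, a contradiction.
\epfv

\subsection{Balls}\label{S5.3}
The next example adapts the coefficient identity of Long \cite{L1}, \cite{L2} to the classical weights on balls. By Theorem \ref{Classical}, $(b)$, its smallest dimension is the least possible for a classical weight.

\begin{propo}\label{Ball}
Let $n\ge2$, let $B\subset\bR^n$ be the open unit ball, and let $w=(1-\|z\|^2)^\gamma$ with $\gamma>-1$ rational. Then Conjecture \ref{IntC} fails for $w$. If $\gamma>0$, then Conjecture \ref{GIC} fails as well.
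\end{propo}

\pf Normalize $w\,dz$ to a probability measure. Put $u=z_1+\sqrt{-1}\,z_2$ and $v=1-u\bar u$, and write $\gamma+n/2=p/q$ with positive integers $p,q$. Then $\arg u$ is uniformly distributed and independent of $v$, and $s=v^{p/q}$ is uniformly distributed on $(0,1)$. Define
\[
f=\frac{(1+u)\big(1-v^p(1+u)^q\big)}{u}.
\]
This is a polynomial in $u$ and $\bar u$, because its numerator vanishes when $u=0$.

Averaging over $\arg u$ for fixed $v$ takes the constant term in $u$. Write $[u^j]$ for the coefficient of $u^j$. For $m\ge1$ and $i=0,1$, the mean of $u^if^m$ is
\[
[u^{m-i}]\,(1+u)^m\int_0^1\big(1-s^q(1+u)^q\big)^m ds
=[u^{m-i}]\,(1+u)^{m-1}\int_0^{1+u}(1-x^q)^m dx .
\]
The last integral equals $c_m+O(u^{m+1})$, where $c_m=\int_0^1(1-x^q)^mdx>0$. So $f^m$ has mean $0$ and $uf^m$ has mean $c_m$, for every $m\ge1$. Thus $\cM_B(\sigma)$ is not a Mathieu subspace.

If $\gamma>0$, then $w$ vanishes on the boundary of $B$, so $\int_B(\Lambda_ih)w\,dz=0$ for every polynomial $h$. Hence $1\notin\im'\Lambda$, and $\im'\Lambda=\cM_B(\sigma)$ by \cite[Proposition 3.3]{Z}.
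\epfv

\begin{rmk}\label{Open}
For $n\ge2$, we have neither proved nor disproved Eq.\,$(\ref{Star})$ for the Laguerre, Jacobi and simplex weights with arbitrary real exponents. The proof of Theorem \ref{Classical}, $(a)$ shows that, for each bound on $\deg f$, the exceptional exponents lie in an algebraic set over $\bQ$ with no point in $\bN^s$. Our method uses that the class of the simplex is of type $(0,0)$, and the analogous statement fails in general for fractional exponents.
\end{rmk}

\end{document}
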